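# The $C^\infty$ closing lemma for geodesic flows on surfaces, by a twistor argument

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $C^\infty$ closing lemma for Riemannian geodesic flows on every closed surface. For a generic metric, and for a generic metric in any conformal class, periodic orbits are dense in the unit tangent bundle, and some sequence of them is equidistributed for Liouville measure. For a generic potential on a closed surface, the periodic orbits of the mechanical system are dense in phase space. The proofs use the complexified geodesic spray of LeBrun and Mason to turn information about the positions of closed orbits into information about their directions.

## 1. Introduction

All metrics and potentials are smooth. "Generic" means belonging to a residual set in the $C^\infty$ topology. Throughout, $M$ is a closed connected surface, not necessarily orientable, and $\pi:SM\to M$ is its unit tangent bundle. A simple periodic orbit is *nondegenerate* if $1$ is not an eigenvalue of its linearized first-return map within the energy level.

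The closing problem for geodesic flows asks whether a given unit vector can be made periodic by a $C^r$-small change of the Riemannian metric. It was left open by Pugh and Robinson [PR, §10]. The difficulty is that a change of metric cannot be localized in phase space, since it affects every direction over its support.

### Previous results

- Rifford [Ri] solved the problem for $r=1$ in all dimensions. This corresponds to a $C^0$-small change of the vector field. He stated the case $r=2$ as a conjecture.
- Irie proved the $C^\infty$ closing lemma [I1] and generic equidistribution [I2] for three-dimensional Reeb flows. Chen [Ch] treated Finsler surfaces. These perturbations leave the Riemannian class.
- For generic Riemannian surfaces, Irie [I1] proved that closed geodesics are dense *in $M$*. Li–Staffa [LS] proved equidistribution *in $M$*; see also Liu–Liu [LL]. These statements concern positions, not directions.
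- Xue [Xu] proved that, for typical small perturbations of a flat torus, periodic orbits become asymptotically dense as the perturbation tends to zero.

To my knowledge, the problem was open for every $r\ge2$, even on surfaces.

### New results

**Theorem A (closing lemma).** *Let $g$ be a metric on $M$, let $v\in SM$, and let $O$ be a neighbourhood of $\pi(v)$. Every $C^\infty$-neighbourhood of $g$ contains a metric, equal to $g$ outside $O$, for which the geodesic with initial velocity $v$ is periodic.*

*Moreover, for a generic metric on $M$, and for a generic metric in any given conformal class, the nondegenerate periodic orbits are dense in $SM$.*

This settles the Pugh–Robinson problem in dimension two for all $r\le\infty$, and hence Rifford's conjecture for surfaces. Higher dimensions are not addressed.

Write $m=dA\,d\theta/2\pi$ for Liouville measure, so that $\pi_*m=dA$.

**Theorem B (equidistribution in phase space).** *For a generic metric on $M$, and for a generic metric in any given conformal class, there are unit-speed closed geodesics $\gamma_1,\gamma_2,\dots$, with repetitions allowed, such that for every $\psi\in C(SM)$*
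$$
\lim_{n\to\infty}\frac{\sum_{j\le n}\int\psi(\dot\gamma_j)\,dt}{\sum_{j\le n}\operatorname{length}(\gamma_j)}=\frac1{\operatorname{Area}(M)}\int_{SM}\psi\,dm .
$$

**Theorem C (potentials).** *Fix a metric on $M$. For generic $U\in C^\infty(M)$, the periodic orbits of $H_U(x,p)=\frac12|p|^2+U(x)$ are dense in $T^*M$.*

Theorem 5.1 below is a sharper version on a fixed energy level.

### Method and credit

LeBrun and Mason [LM] studied Zoll surfaces by continuing the geodesic spray holomorphically to complex directions. Together with the Cauchy–Riemann operator of the fibres, the continued spray defines a complex structure away from the real directions. This construction does not need closed geodesics, and we use it to produce them. There are three steps.

1. Suppose that an open set $W\subset SM$ misses all periodic orbits of all nearby metrics. The Weyl law of embedded contact homology then gives an invariant measure that vanishes on $W$ and projects to area.
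2. This measure defines a holomorphic function on the twistor space. Along $W$, its boundary value gives a first integral that is analytic and strictly monotone in the direction.
3. Such first integrals cannot exist, with uniform bounds, for an open set of metrics.

Several ingredients come from elsewhere. We use the branched double cover of one half of the LeBrun–Mason space, which is the transport twistor space of Bohr–Paternain [BP]. Its relation to invariant distributions, and the wavefront argument of §6, are due to Bohr–Lefeuvre–Paternain [BLP]. The idea of differentiating a Weyl law comes from Marques–Neves–Song [MNS] and Irie [I2].

The holomorphic function of Lemma 2.1 and its Cayley transform appear in Han's recent paper [Ha]. He shows that, for an *ergodic* geodesic flow on a surface, Liouville measure is the only invariant measure projecting to area. Flaminio [Fl] proved the flip-invariant version for positively curved spheres. Neither hypothesis is generic. The main new steps here are Proposition 3.1, its use in Theorem 5.1, and Propositions 6.1 and 7.1.

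## 2. Invariant measures and holomorphic functions

Let $N$ be a connected oriented Riemannian surface, not necessarily complete. Use isothermal coordinates $z=x+iy$, with metric $e^{2\lambda}|dz|^2$, and let $\theta$ be the angle of a unit vector. The geodesic vector field is
$$
X=e^{-\lambda}\left[e^{i\theta}(\partial_z+i\lambda_z\partial_\theta)+e^{-i\theta}(\partial_{\bar z}-i\lambda_{\bar z}\partial_\theta)\right].
$$

Let $Z$ be the open unit disc bundle, with fibre coordinate $\zeta=re^{i\theta}$. Continuing $e^{\lambda+i\theta}X$ holomorphically in $\zeta$ gives
$$
\Xi=\partial_{\bar z}+\zeta^2\partial_z+(\lambda_{\bar z}-\zeta^2\lambda_z)\,\zeta\partial_\zeta .
$$
A function $G$ on $Z$ is *holomorphic* if $\Xi G=\partial_{\bar\zeta}G=0$. This system is elliptic, because $\bar w+\zeta^2w\ne0$ when $w\neq0$ and $|\zeta|<1$. So its distributional solutions are smooth.

If $G$ is holomorphic, then $G_r(z,\theta)=G(z,re^{i\theta})$ is annihilated by
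$$
\partial_{\bar z}+r^2e^{2i\theta}\partial_z-i(\lambda_{\bar z}-r^2e^{2i\theta}\lambda_z)\partial_\theta .
$$
As $r\to1$, this vector field converges smoothly to $e^{\lambda+i\theta}X$. Hence, on any open subset of $SN$,
$$
G_r\to G_1\ \text{ in }L^1_{\rm loc}\quad\Longrightarrow\quad XG_1=0. \tag{2.1}
$$

Call a positive measure $\mu$ on $SN$ **balanced** if

- $\int X\psi\,d\mu=0$ for all $\psi\in C_c^\infty(SN)$;
- $\mu$ is invariant under the flip $v\mapsto-v$;
- $\pi_*\mu=dA$.

Disintegrate such a measure as $\mu=\mu_z\,dA$, with probability measures $\mu_z$ on the fibres. Put
$$
a_k(z)=\int e^{-iks}\,d\mu_z(s),\qquad
F(z,\zeta)=\int\frac{e^{is}+\zeta}{e^{is}-\zeta}\,d\mu_z(s)=1+2\sum_{k\ge1}a_k(z)\zeta^k .
$$
The function $F$ does not depend on the oriented chart, and $\operatorname{Re}F>0$.

**Lemma 2.1.** *Let $\mu$ be balanced.*

*(a) The measures $\mu_z$ can be chosen to depend weakly continuously on $z$. With this choice, $F$ is holomorphic on $Z$.*

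*(b) If $F=1$ over a nonempty open subset of $N$, then $\mu=m$.*

*Proof.* We have $|a_k|\le1$, $a_0=1$, and $a_k=0$ for odd $k$. Since $X$ preserves $m$, the distribution $\mu/m=\sum a_ke^{ik\theta}$ is annihilated by $X$. Comparing Fourier coefficients, as in [GK], gives
$$
(\partial_z-k\lambda_z)a_k+\bigl(\partial_{\bar z}+(k+2)\lambda_{\bar z}\bigr)a_{k+2}=0. \tag{2.2}
$$
On the other hand,
$$
\Xi(a_k\zeta^k)=\zeta^k(\partial_{\bar z}+k\lambda_{\bar z})a_k+\zeta^{k+2}(\partial_z-k\lambda_z)a_k .
$$
Sum over even $k\ge0$. By (2.2), only $\partial_{\bar z}a_0=0$ remains. Thus $\Xi F=\partial_{\bar\zeta}F=0$ in distributions, and $F$ has a smooth representative.

On every fibre, this representative has nonnegative real part and equals $1$ at the origin. Herglotz's theorem therefore defines $\mu_z$ for every $z$. The Fourier coefficients of these measures are smooth in $z$, which proves (a).

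For (b), equation (2.2) with $k=0$ says that $e^{2\lambda}a_2$ is holomorphic in each chart. It vanishes on an open set, so $a_2\equiv0$ on $N$. Inductively, if $a_k\equiv0$, then $e^{(k+2)\lambda}a_{k+2}$ is holomorphic, and it vanishes for the same reason. ∎

**Lemma 2.2 (a gap gives a first integral).** *Let $B$ be a coordinate disc, and let $I,J$ be open arcs with $\bar J\subset I$. Suppose that a balanced measure on $SB$ vanishes on $B\times I$. Then there is a continuous real function $h$ on $B\times J$, constant along orbit segments in $B\times J$, such that*
$$
\partial_\theta h\ge\tfrac12,\qquad |\partial_\theta^nh|\le C_n\quad(n\ge0). \tag{2.3}
$$
*The constants $C_n$ depend only on $I$ and $J$, and not on the metric.*

*Proof.* By weak continuity, $\mu_z(I)=0$ for every $z\in B$. So $iF_r$ converges uniformly on $B\times J$ to
$$
h(z,\theta)=\int\cot\frac{s-\theta}{2}\,d\mu_z(s).
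$$
By (2.1), $Xh=0$ weakly. Being continuous, $h$ is constant along orbit segments. The bounds follow by differentiating the kernel, whose first derivative is $\frac12\csc^2\frac{s-\theta}2\ge\frac12$. ∎

## 3. A small perturbation removes a gap

**Proposition 3.1.** *Let $B\subset\mathbb R^2$ be a disc with metric $e^{2\lambda}|dz|^2$, and let $I$ be a nonempty open arc. For all $k\ge1$ and $\varepsilon>0$ there is $u\in C_c^\infty(B)$, with $\|u\|_{C^k}<\varepsilon$, such that every balanced measure of $e^{2(\lambda+u)}|dz|^2$ gives positive mass to $B\times I$.*

*Proof.* After a rigid motion, $0\in B$ and $I$ contains the closure of $J=(-j,j)$ for some $0<j<\pi/2$. Geodesics with direction in $J$ are graphs over the $x$-axis, and they satisfy
$$
y'=\tan\theta,\qquad \theta'=\lambda_y-\lambda_x\tan\theta. \tag{3.1}
$$

Choose $\psi\in C_c^\infty((-1,1)^2)$ with $\int\psi_y(s,0)\,ds=1$, and set
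$$
u_\delta(x,y)=\delta^{k+1}\psi(x/\delta,y/\delta).
$$
Then $\|u_\delta\|_{C^k}=O(\delta)$. Suppose that the proposition fails. For every small $\delta$, Lemma 2.2 then gives a first integral $h_\delta$ on $B\times J$ for the metric $e^{2(\lambda+u_\delta)}|dz|^2$, satisfying (2.3). All constants below are independent of $\delta$.

Let $\gamma_q(x)=(y_q(x),\theta_q(x))$ be the solution of the *unperturbed* system (3.1) with $\gamma_q(0)=q$. Fix a small $r>0$, and then a small neighbourhood of $q=0$, so that:

- these solutions stay in $B\times J$ for $|x|\le2r$;
- both $(y_q(r),y_q(2r))$ and $(y_q(-r),y_q(-2r))$ are coordinate systems for $q$.

The second condition can be met because short geodesics have no conjugate points.

Let $\delta<r$. The perturbation vanishes for $|x|\ge\delta$. So $h_\delta$ has a constant value $h_\delta^+(q)$ along $\gamma_q|_{[\delta,2r]}$, and a constant value $h_\delta^-(q)$ along $\gamma_q|_{[-2r,-\delta]}$.

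*Step 1: for each $n$, the functions $h_\delta^\pm$ are uniformly bounded in $C^n$ on a fixed neighbourhood of $0$.*

In the coordinates $(a,b)=(y_q(r),y_q(2r))$ we have two expressions,
$$
h_\delta^+(a,b)=h_\delta\bigl(r,a,\Theta_1(a,b)\bigr)=h_\delta\bigl(2r,b,\Theta_2(a,b)\bigr),
$$
where $\Theta_1$ and $\Theta_2$ are smooth and independent of $\delta$. By (2.3), the first expression bounds every $\partial_b^nh_\delta^+$, and the second bounds every $\partial_a^nh_\delta^+$.

Multiply by a fixed cutoff and integrate by parts in each variable separately. The Fourier transform of the product is $O((1+|\xi|)^{-n})$ for every $n$. This bounds the mixed derivatives too. The argument for $h_\delta^-$ is the same.

*Step 2: an upper bound.*

Let $q=(y,0)$ lie in this neighbourhood, with $y\ge2\delta$. For $|x|\le\delta$ we have $y_q(x)=y+O(\delta^2)>\delta$. So $\gamma_q$ misses the perturbation, and $h_\delta^+(q)=h_\delta^-(q)$.

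Thus $y\mapsto(h_\delta^+-h_\delta^-)(y,0)$ vanishes to infinite order at $y=2\delta$. Step 1 and Taylor's theorem give
$$
h_\delta^+(0)-h_\delta^-(0)=O(\delta^n)\qquad\text{for every }n. \tag{3.2}
$$

*Step 3: a lower bound.*

Let $\gamma_0+(\Delta y,\Delta\theta)$ be the perturbed geodesic that agrees with $\gamma_0$ at $x=-\delta$. The perturbation adds the term
$$
\delta^k\bigl(\psi_y(x/\delta,y/\delta)-\psi_x(x/\delta,y/\delta)\tan\theta\bigr)
$$
to the second equation of (3.1). On $[-\delta,\delta]$, Gronwall's inequality gives $|\Delta y|+|\Delta\theta|=O(\delta^{k+1})$. The first equation then improves this to $\Delta y=O(\delta^{k+2})$.

In particular, $y=O(\delta^2)$ and $\theta=O(\delta)$ along the perturbed geodesic. Integrating the second equation now gives
$$
\Delta\theta(\delta)=\delta^k\int_{-\delta}^{\delta}\psi_y(x/\delta,0)\,dx+O(\delta^{k+2})=\delta^{k+1}+O(\delta^{k+2}).
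$$

Since $h_\delta$ is constant along the perturbed geodesic,
$$
h_\delta^-(0)-h_\delta^+(0)=h_\delta\bigl(\delta,\gamma_0(\delta)+(\Delta y,\Delta\theta)(\delta)\bigr)-h_\delta\bigl(\delta,\gamma_0(\delta)\bigr).
$$
The identity $h_\delta(\delta,\gamma_q(\delta))=h_\delta^+(q)$ and Step 1 show that $h_\delta(\delta,\cdot,\cdot)$ is uniformly Lipschitz near $\gamma_0(\delta)$. Together with $\partial_\theta h_\delta\ge\frac12$, this gives
$$
h_\delta^-(0)-h_\delta^+(0)\ge\tfrac12\delta^{k+1}-O(\delta^{k+2}).
$$
For small $\delta$ this contradicts (3.2). ∎

## 4. Three lemmas on periodic orbits and measures

We use the following theorem from embedded contact homology. The asymptotic formula is due to Cristofaro-Gardiner, Hutchings and Ramos [CHR]. All three properties are collected in [I1, §2.3].

**Weyl law.** *Let $(Y,\alpha)$ be a closed connected contact three-manifold. There are functions $c_k:C^\infty(Y)\to[0,\infty)$, $k\ge1$, such that:*

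1. *$c_k(w)$ is a finite sum of periods of closed Reeb orbits of $e^w\alpha$;*
2. *$c_k$ is monotone, and $c_k(w+s)=e^sc_k(w)$ for constants $s$;*
3. *$c_k(w)^2/2k\to\int_Ye^{2w}\alpha\wedge d\alpha$ as $k\to\infty$.*

**Lemma 4.1.** *Let $\varphi\in C^\infty(Y)$ have mean $\bar\varphi$ with respect to $\alpha\wedge d\alpha$, and let $\varepsilon>0$. For some $t\in[0,\varepsilon]$, the form $e^{t\varphi}\alpha$ has a closed Reeb orbit on which the time average of $\varphi$ exceeds $\bar\varphi-\varepsilon$.*

*Proof.* Suppose that all these averages are at most $a=\bar\varphi-\varepsilon$. Fix $k$ and $\eta>0$. By property 2, there is $T$ with $c_k(w+t\varphi)\le T$ whenever $|w|\le1$ and $t\in[0,\varepsilon]$.

Put $\alpha_t=e^{w+t\varphi}\alpha$. If $w$ is sufficiently $C^\infty$-small, then for $t\in[0,\varepsilon]$ every closed orbit of $\alpha_t$ of period at most $T$ has $\varphi$-average at most $a+\eta$. Otherwise Arzelà–Ascoli would give a limit orbit contradicting our assumption.

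Choose such a $w$ so that, for almost every $t$, all simple closed orbits of $\alpha_t$ are nondegenerate. This is standard parametric transversality (compare [I2]). Changing $w$ near an embedded orbit moves its return point in any direction. So by Sard–Smale, for generic $w$ the pairs $(t,\text{simple orbit})$ form a transversely cut out one-manifold. The regular values of $t$ on this manifold have the required property.

The nondegenerate simple orbits lie on countably many smooth local branches $\gamma_t$. Since closed orbits are critical points of the action, their periods satisfy
$$
\frac d{dt}\int_{\gamma_t}\alpha_t=\int_{\gamma_t}\varphi\,\alpha_t .
$$

The function $c(t)=c_k(w+t\varphi)$ is Lipschitz by property 2. By property 1, at almost every $t$ it equals one of countably many smooth functions, each a finite sum of branch periods. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence $c'\le(a+\eta)c$ almost everywhere.

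Integrate, and let $w\to0$ and then $\eta\to0$. This gives $c_k(\varepsilon\varphi)\le e^{a\varepsilon}c_k(0)$. By property 3, the mean of $e^{2\varepsilon\varphi}$ is at most $e^{2a\varepsilon}$. But Jensen's inequality makes it at least $e^{2\varepsilon\bar\varphi}$, a contradiction. ∎

**Lemma 4.2.** *Let $Q$ be a weak-$*$ compact convex set of measures on a compact space. Let $\ell$ be a linear functional on a vector space $\mathcal F$ of continuous real functions. Suppose that for each $\varphi\in\mathcal F$ some $\mu\in Q$ satisfies $\mu(\varphi)\ge\ell(\varphi)$. Then some $\mu\in Q$ agrees with $\ell$ on all of $\mathcal F$.*

*Proof.* Take $\varphi_1,\dots,\varphi_n\in\mathcal F$. By hypothesis, no hyperplane strictly separates the point $(\ell(\varphi_j))_j$ from the compact convex image of $Q$ in $\mathbb R^n$. So the point lies in that image. Now use the finite intersection property. ∎

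Let $E$ be a regular value of a potential $U$; the case $E>\max U$ is allowed. For $u$ compactly supported in $\{U<E\}$, put
$$
U_u=E-e^{2u}(E-U).
$$
Over $\{U<E\}$, the orbits of $H_{U_u}$ of energy $E$ are reparametrized geodesics of the Jacobi metric
$$
g_u=2e^{2u}(E-U)\,g.
$$
The choice $U=0$, $E=\frac12$ gives $g_u=e^{2u}g$.

**Lemma 4.3.** *Let $\gamma$ be a simple periodic orbit of $H_U$ of energy $E$ whose projection meets an open set $B\subset\{U<E\}$. There are arbitrarily $C^\infty$-small $u\in C_c^\infty(B)$, vanishing to first order along that projection, such that $\gamma$ is a nondegenerate periodic orbit of $H_{U_u}$.*

*Proof.* Near a point of $B$, the projection consists of finitely many geodesic arcs of the Jacobi metric. So some short subarc has a neighbourhood in $B$ that meets no other arc. The orbit may traverse this subarc in both directions.

Take Fermi coordinates $(t,y)$ along the subarc. Choose $w$ supported in the neighbourhood and equal to $-\frac12\beta(t)y^2$ near the subarc, where $\beta\ge0$ is a nonzero bump function. For $u=sw$ the orbit persists, and the curvature along the subarc becomes $K+s\beta$.

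The linearized return map $P(s)$ is a product of constant symplectic matrices and transfer matrices $A(s)$ of $y''+(K+s\beta)y=0$, one for each passage. Write $\omega=dy\wedge dy'$, and use a dot for $\partial_s$. If $y$ is the solution with initial data $\xi\ne0$, then
$$
\omega(A\xi,\dot A\xi)=\int (y\dot y'-y'\dot y)'\,dt=-\int\beta y^2\,dt<0 .
$$
By the product rule, $\omega(P\xi,\dot P\xi)<0$ for every $\xi\ne0$.

Suppose that $1$ is an eigenvalue of $P(s)$ throughout an interval. On a subinterval where $P-1$ has constant rank, choose a smooth $\xi(s)\ne0$ with $P\xi=\xi$. Differentiating this equation gives
$$
\omega(P\xi,\dot P\xi)=\omega(\xi,\dot\xi)-\omega(P\xi,P\dot\xi)=0,
$$
a contradiction. So $\gamma$ is nondegenerate for a dense set of $s$. ∎

## 5. The closing lemma

For a compact set $D\subset M$, let $C_D^\infty$ be the Fréchet space of smooth functions supported in $D$.

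**Theorem 5.1.** *Let $E$ be a regular value of $U$, and let $D\subset\{U<E\}$ be compact. For generic $u\in C_D^\infty$, the nondegenerate periodic orbits are dense in the part of $\{H_{U_u}=E\}$ lying over the interior of $D$.*

*Proof.* We first recall the classical contact form on $Y=\{H_U=E\}$. Choose $\chi:M\to[0,1]$ equal to $1$ near $\{U=E\}$ and to $0$ near $D$. Put
$$
G=-\epsilon\,\chi(x)\,p(\nabla U),\qquad \alpha=(p\,dx+dG)|_Y .
$$
On the Hamiltonian vector field, $\alpha$ takes the value
$$
(1+O(\epsilon))|p|^2+\epsilon\chi|\nabla U|^2,
$$
which is positive on $Y$ for small $\epsilon>0$. So $\alpha$ is a contact form, and its Reeb orbits are the reparametrized Hamiltonian orbits.

The map $(x,p)\mapsto(x,e^{u}p)$ sends $Y$ onto $\{H_{U_u}=E\}$. Since $u$ and $\chi$ have disjoint supports, it pulls $p\,dx+dG$ back to $e^u\alpha$. We may therefore study the Reeb flows of $e^u\alpha$ on the fixed manifold $Y$. Over the interior of $D$, this flow is the geodesic flow of $g_u$, and the contact volume is a constant multiple of its Liouville measure.

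Let $W=B\times I$, where $B$ is an isothermal disc with closure in the interior of $D$, and $I$ is an open arc. Replace $Y$ by the component containing $\pi^{-1}(B)$.

*Claim: the set of $u$ for which some periodic orbit meets $W$ is dense in $C^\infty_D$.*

Suppose that no periodic orbit meets $W$ for any $u$ in a nonempty open set $\mathcal U$. By reversibility, none meets the flipped set $-W$ either.

Fix $u\in\mathcal U$. Let $Q$ be the set of probability measures on $Y$ that are invariant under the Reeb flow of $e^u\alpha$ and vanish on the open set $W\cup(-W)$. It is compact and convex. For $\varphi\in C_c^\infty(B)$, regarded as a function on $Y$, let $\ell(\varphi)$ be its mean for the contact volume of $e^u\alpha$.

Lemma 4.1 gives $t_n\to0$ and closed orbits of $e^{u+t_n\varphi}\alpha$ with $\varphi$-average greater than $\ell(\varphi)-1/n$. For large $n$ we have $u+t_n\varphi\in\mathcal U$, so these orbits avoid $W\cup(-W)$. The Reeb vector fields converge. Hence any limit $\mu$ of the normalized orbit measures lies in $Q$ and satisfies $\mu(\varphi)\ge\ell(\varphi)$.

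By Lemma 4.2, some $\mu\in Q$ agrees with $\ell$ on $C_c^\infty(B)$. Over $B$, its projection is thus a positive multiple of the area of $g_u$. Restrict $\mu$ to $\pi^{-1}(B)$, average it with its flip, and rescale. The result is a balanced measure for $(B,g_u)$ that vanishes on $W$.

Such a measure exists for *every* $u\in\mathcal U$. But $\mathcal U$ contains all smooth elements of some $C^k$-ball in $C_D^\infty$. This contradicts Proposition 3.1 and proves the claim.

By the claim and Lemma 4.3, the set of $u$ with a nondegenerate periodic orbit meeting $W$ is dense. It is open by the implicit function theorem. Intersect these sets over a countable base of boxes $W$. ∎

**Proof of Theorem A.** Take $U=0$ and $E=\frac12$. Let $D\subset O$ be a closed disc around $\pi(v)$. Theorem 5.1 gives $u_n\to0$ in $C_D^\infty$ and periodic unit vectors $v_n$ for $e^{2u_n}g$ with $v_n\to v$. By cutting off affine maps in a chart, we obtain diffeomorphisms $\Psi_n$ supported in $D$, with $d\Psi_n(v)=v_n$ and $\Psi_n\to\mathrm{id}$ in $C^\infty$. The metrics $\Psi_n^*(e^{2u_n}g)$ prove the first assertion.

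For the second, identify all unit tangent bundles with the bundle of oriented directions, and let $W$ be a nonempty open subset of it. Having a nondegenerate periodic orbit through $W$ is an open condition on the metric. By Theorem 5.1 with $D=M$, it is dense in each conformal class, and so also in the space of all metrics. Intersect over a countable base. ∎

**Proof of Theorem C.** Let $W\subset T^*M$ be nonempty and open. The set of potentials with a nondegenerate periodic orbit through $W$ is open.

To see that it is dense, fix $U$. By Sard's theorem, there is $(x,p)\in W$ with $p\ne0$ such that $E=H_U(x,p)$ is a regular value of $U$. Let $D\subset\{U<E\}$ be a closed disc around $x$. For small $u\in C_D^\infty$, the level $\{H_{U_u}=E\}$ still meets $W$ over the interior of $D$, so Theorem 5.1 applies. Intersect over a countable base. ∎

## 6. Metrics with conjugate points

**Proposition 6.1.** *Suppose that $(M,g)$ has conjugate points and that its nondegenerate periodic orbits are dense in $SM$. Then $m$ is the only balanced measure.*

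*Proof.* Let $\mu$ be balanced. Let $N=M$ if $M$ is orientable, and otherwise let $N$ be the orientation cover. Lift $\mu$ to $SN$ and form $F$ as in §2.

The function $(F-1)/(F+1)$ is holomorphic, bounded by $1$, and zero on the zero section. Let $f\in L^\infty(SN)$ be its radial boundary value. By (2.1), $Xf=0$.

Let $V=\partial_\theta$, and let $\Phi_t$ be the geodesic flow. The wavefront set of $f$ has three properties (see [Hö, Ch. 8]).

- It lies in $\{\xi:\xi(X)=0\}$, because $Xf=0$.
- It is invariant under the cotangent lift of $\Phi_t$, because $f\circ\Phi_t=f$.
- It lies in $\{\xi:\xi(V)\ge0\}$.

For the third property, cut $f$ off in the base. Its Fourier transform on $\mathbb R^2\times S^1$ is bounded and vanishes at negative angular frequencies. A further cutoff in $\theta$ convolves this transform with a rapidly decreasing sequence. The result decays rapidly in every closed cone on which $\xi(V)<0$.

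Choose $v$ whose geodesic contains a pair of conjugate points. Suppose that a covector $\xi\ne0$ at $v$ lies in $\operatorname{WF}(f)$. Transport it to $\xi_t$ at $\Phi_tv$, and set $j(t)=\xi_t(V)$. Then $j\ge0$ on $\mathbb R$.

We have $j'=\xi_t([X,V])$, and the structure equation $[X,[X,V]]=-KV$ gives
$$
j''+Kj=0 .
$$
Also $j\not\equiv0$, because $X,V,[X,V]$ form a frame. By Sturm's separation theorem, $j$ has a zero, and this zero is simple. That contradicts $j\ge0$. Hence $f$ is smooth on an open set containing $v$, which we may take to be flow-invariant.

Reversing the orientation conjugates $F$. So $\operatorname{Re}f$ and $(\operatorname{Im}f)^2$ descend to smooth first integrals on an open invariant subset of $SM$. At a periodic point, the differential of a first integral is fixed by the linearized return map. It therefore vanishes if the orbit is nondegenerate. Such orbits are dense, so both functions are locally constant.

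It follows that $f$ is constant on some box $B\times I$. By the F. and M. Riesz uniqueness theorem, $(F-1)/(F+1)$ is constant on almost every fibre over $B$. Its value at the origin is $0$. So $F=1$ over $B$, and Lemma 2.1(b) gives $\mu=m$. ∎

## 7. Metrics without conjugate points

For a closed geodesic $\gamma$, let $\delta_\gamma$ be the average of the arclength measures on its two oriented lifts to the unit tangent bundle. Let $P_g$ be the weak-$*$ closed convex cone generated by the measures $\delta_\gamma$.

**Proposition 7.1.** *Suppose that $e^{2u}g$ has no conjugate points for all $u$ in a $C^\infty$-neighbourhood of $0$. Then $m\in P_g$.*

The hypothesis forces $\chi(M)<0$. Indeed, the universal cover is a plane. If $\chi(M)=0$, Hopf's theorem [Ho] would make all the metrics $e^{2u}g$ flat, which is impossible.

Let $N$ be $M$ or its orientation cover, as in §6. It suffices to prove the conclusion on $N$ and project to $M$. Put $\Gamma=\pi_1N$, and fix an auxiliary hyperbolic metric. We use two classical results.

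**Geodesics at infinity** (Morse [Mo], Green [Gr]; see also [Eb]). For a metric on $N$ without conjugate points, every geodesic of the universal cover stays within bounded distance of a hyperbolic geodesic. The bound is locally uniform in the metric. So each geodesic has two distinct endpoints on the circle at infinity, and they depend continuously on its initial vector and on the metric. Two distinct geodesics of the same metric cross if and only if their endpoints are linked, and then they cross exactly once.

**Currents** (Bonahon [B1, B2]). A *current* is a $\Gamma$-invariant Radon measure on the unordered pairs of distinct points at infinity. Closed curves define currents, and their nonnegative combinations are dense. The intersection number $i(c,c')$ is the $c\times c'$ measure of the set of linked pairs modulo $\Gamma$. It is finite, symmetric, bilinear and continuous.

A finite invariant measure $\sigma$ for $g$ lifts to the product of arclength and a *transverse measure* on oriented geodesics. Pushing the transverse measure to the endpoints defines a current $[\sigma]_g$. In particular, $[\delta_\gamma]_g$ is the current of $\gamma$. The map $(g,\sigma)\mapsto[\sigma]_g$ is continuous. This follows from continuity of the endpoints, since geodesics with endpoints in a given compact set of pairs all meet a fixed compact set.

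We need two Crofton formulas, of the kind used in [CF, Ot]. For a balanced measure $\nu$, with its continuous disintegration from Lemma 2.1, set
$$
\kappa_\nu(v)=\int|v\wedge w|\,d\nu_{\pi(v)}(w).
$$
Thus $\kappa_m(v)=\frac2\pi|v|$. Put $L_g=\frac\pi2[m_g]_g$.

**Lemma 7.2.** *Let $g$ and $g'$ have no conjugate points. Let $\sigma$ be a finite invariant measure for $g$, and let $\nu$ be balanced for $g$. Then*
$$
i([\nu]_g,[\sigma]_g)=\int\kappa_\nu\,d\sigma, \tag{7.1}
$$
$$
i(L_{g'},[\sigma]_g)\le\int|v|_{g'}\,d\sigma(v),\quad\text{with equality if }g'=g. \tag{7.2}
$$

*Proof.* The unit vectors based on a smooth arc $c(s)$ and transverse to it form a cross-section of the flow. On this section, the transverse measure of $\nu$ is
$$
|\dot c(s)\wedge w|\,d\nu_{c(s)}(w)\,ds .
$$
To see this, integrate a continuous test function over a flow box, divide by the duration of the box, and let the duration tend to zero. The limit is justified by the weak continuity of $z\mapsto\nu_z$. So the transverse crossings of $c$ have total measure $\int\kappa_\nu(\dot c)\,ds$.

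Let $\Omega$ be a Borel fundamental domain in the universal cover. Each $\Gamma$-orbit of linked pairs of $g$-geodesics contains exactly one pair crossing in $\Omega$. Apply the preceding formula to the part of each geodesic that lies in $\Omega$, and integrate against the transverse measure of $\sigma$. This gives (7.1), and with it the equality in (7.2).

Now take a $g'$-geodesic and a $g$-geodesic with linked endpoints. They meet at least once, so some translate of the pair meets in $\Omega$. The $g'$-geodesics tangent to a fixed smooth curve form a null set for the transverse Liouville measure. The same integration therefore gives the inequality in (7.2). ∎

*Proof of Proposition 7.1.* Work on $N$, and let $A$ be its area. Set
$$
Q=\{\sigma\in P_g:[\sigma]_g=[m]_g\}.
$$
By the equality in (7.2), every element of $Q$ has mass $A$. So $Q$ is compact and convex.

Lift $\varphi\in C^\infty(M)$ to $N$. For small $t\ge0$, the metric $g_t=(1+t\varphi)^2g$ has no conjugate points. Write $m_t=m_{g_t}$, $[m_t]=[m_t]_{g_t}$ and $L_t=L_{g_t}$.

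Fix $t>0$. Approximate $[m_t]$ by combinations $c_n$ of closed curves, and represent these curves by closed **$g$-geodesics**. The resulting measures lie in $P_g$, and their masses $i(L_0,c_n)$ are bounded. A subsequence converges to some $\sigma_t\in P_g$ with $[\sigma_t]_g=[m_t]$.

By (7.2) and the symmetry of $i$,
$$
\sigma_t(1)=i(L_0,[m_t])=i(L_t,[m_0])\le\int(1+t\varphi)\,dA .
$$
By (7.2) again,
$$
\int(1+t\varphi)^2\,dA=i(L_t,[m_t])=i(L_t,[\sigma_t]_g)\le\sigma_t(1)+t\,\sigma_t(\varphi).
$$
Combining the two inequalities and dividing by $t$ gives
$$
\sigma_t(\varphi)\ge\int\varphi\,(1+t\varphi)\,dA .
$$

As $t\to0$, the masses $\sigma_t(1)$ stay bounded and $[m_t]\to[m_0]$. So a subsequential limit $\sigma$ lies in $Q$ and satisfies $\sigma(\varphi)\ge m(\varphi)$.

By Lemma 4.2, some $\nu\in Q$ agrees with $m$ on all functions lifted from $M$. If $N\ne M$, average $\nu$ under the deck involution. This involution is an isometry, so it preserves $Q$. We may therefore assume that $\nu$ is balanced.

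Finally, apply (7.1) and the expansion
$$
|\sin s|=\frac2\pi-\frac4\pi\sum_{k\ge1}\frac{\cos2ks}{4k^2-1}.
$$
Let $a_k$ be the Fourier coefficients of $\nu$. Since $[\nu]_g=[m]_g$, we obtain
$$
\frac{2A}\pi=i([m]_g,[m]_g)=i([\nu]_g,[\nu]_g)=\frac{2A}\pi-\frac4\pi\sum_{k\ge1}\frac1{4k^2-1}\int_N|a_{2k}|^2\,dA .
$$
So $a_{2k}=0$ for all $k\ge1$. The odd coefficients vanish by flip invariance. Hence $m=\nu\in P_g$. ∎

## 8. Proof of Theorem B

Let $\mathcal M$ be the space of all metrics, or a conformal class. Let $\mathcal N\subset\mathcal M$ consist of the metrics without conjugate points. Simple zeros of Jacobi fields persist under perturbation, so $\mathcal N$ is closed and its boundary is nowhere dense. On the interior of $\mathcal N$, Proposition 7.1 gives $m\in P_g$.

For $\varphi\in C^\infty(M)$ and $n\ge1$, consider the metrics that have a nondegenerate closed geodesic on which the average of $\varphi$ exceeds its area average minus $1/n$. They form an open subset of $\mathcal M$. This subset is dense, by Lemma 4.1 applied to the unit cotangent bundle, followed by Lemma 4.3. Both perturbations are conformal.

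Intersect these subsets over all $n$ and a countable uniformly dense set of functions $\varphi$. Intersect also with the residual set of Theorem A, and remove $\partial\mathcal N$. The result is residual.

Let $g$ belong to this set but not to $\mathcal N$. The probability measures in $P_g$ form a compact convex set. For every $\varphi\in C^\infty(M)$, the maximum of $\mu(\varphi)$ over this set is at least the area average of $\varphi$. By Lemma 4.2 and rescaling, $P_g$ contains a balanced measure. By Proposition 6.1, that measure is $m$.

Thus $m\in P_g$ for generic $g\in\mathcal M$. Approximating the weights by rational numbers, we obtain finite lists of oriented closed geodesics whose normalized arclength measures converge to $m/\operatorname{Area}(M)$. Concatenate these lists. Repeat the $n$-th list until the total length used so far is at least $n$ times the length of the $(n+1)$-st list. The normalized partial sums of the resulting sequence have the same limit. ∎

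## References

[B1] F. Bonahon, *Bouts des variétés hyperboliques de dimension 3*, Ann. of Math. 124 (1986).

[B2] F. Bonahon, *The geometry of Teichmüller space via geodesic currents*, Invent. Math. 92 (1988).

[BLP] J. Bohr, T. Lefeuvre, G. P. Paternain, *Invariant distributions and the transport twistor space of closed surfaces*, arXiv:2301.07391.

[BP] J. Bohr, G. P. Paternain, *The transport Oka–Grauert principle for simple surfaces*, J. Éc. polytech. Math. 10 (2023).

[CF] C. Croke, A. Fathi, *An inequality between energy and intersection*, Bull. London Math. Soc. 22 (1990).

[Ch] D. Chen, *On the $C^\infty$ closing lemma for Hamiltonian flows on symplectic 4-manifolds*, arXiv:1904.09900.

[CHR] D. Cristofaro-Gardiner, M. Hutchings, V. G. B. Ramos, *The asymptotics of ECH capacities*, Invent. Math. 199 (2015).

[Eb] P. Eberlein, *Geodesic flow in certain manifolds without conjugate points*, Trans. Amer. Math. Soc. 167 (1972).

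[Fl] L. Flaminio, *Une remarque sur les distributions invariantes par les flots géodésiques des surfaces*, C. R. Acad. Sci. Paris 315 (1992).

[GK] V. Guillemin, D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980).

[Gr] L. W. Green, *Surfaces without conjugate points*, Trans. Amer. Math. Soc. 76 (1954).

[Ha] X. Han, *Invariant measures with uniform projection on surfaces and billiards*, arXiv:2611.18817.

[Ho] E. Hopf, *Closed surfaces without conjugate points*, Proc. Nat. Acad. Sci. USA 34 (1948).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[I1] K. Irie, *Dense existence of periodic Reeb orbits and ECH spectral invariants*, J. Mod. Dyn. 9 (2015); arXiv:1508.07542.

[I2] K. Irie, *Equidistributed periodic orbits of $C^\infty$-generic three-dimensional Reeb flows*, J. Symplectic Geom. 19 (2021).

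[LL] H. Liu, L. Liu, *Equidistributed closed geodesics on closed Finsler and Riemannian surfaces*, arXiv:2206.15152.

[LM] C. LeBrun, L. J. Mason, *Zoll manifolds and complex surfaces*, J. Differential Geom. 61 (2002).

[LS] X. Li, B. Staffa, *On the equidistribution of closed geodesics and geodesic nets*, arXiv:2205.13694.

[MNS] F. C. Marques, A. Neves, A. Song, *Equidistribution of minimal hypersurfaces for generic metrics*, Invent. Math. 216 (2019).

[Mo] M. Morse, *A fundamental class of geodesics on any closed surface of genus greater than one*, Trans. Amer. Math. Soc. 26 (1924).

[Ot] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).

[PR] C. Pugh, C. Robinson, *The $C^1$ closing lemma, including Hamiltonians*, Ergodic Theory Dynam. Systems 3 (1983).

[Ri] L. Rifford, *Closing geodesics in $C^1$ topology*, J. Differential Geom. 91 (2012).

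[Xu] J. Xue, *Closing lemma and KAM normal form*, arXiv:2207.06208.
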